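\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\HH}{H}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

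\title[Companion forms with torsion coefficients]{Companion forms with torsion coefficients over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a companion forms theorem for Hilbert modular forms with coefficients in any finite local ring, such as $\Z/l^n$. It holds for every prime $l$, every totally real field and every irreducible residual representation. The companion has the same level as the original form, and exists in every possible parallel weight, including weight one. The theorem is deduced from a Galois-theoretic description of the ordinary eigenforms, and of the weight one eigenforms, over such rings.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be an ordinary mod $l$ eigenform of weight $2\le k\le l$ and level prime to $l$. Locally at $l$, its Galois representation $\rb_f$ is an extension of one character by another. Serre predicted that this extension splits exactly when a twist of $\rb_f$ comes from a second form, of weight $l+1-k$, for which the two characters have changed places. The existence of this \emph{companion form} was proved in almost all cases by Gross \cite{Gro} and Coleman--Voloch \cite{CV}.

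Gee \cite{Gee} extended the result to Hilbert modular forms of parallel weight over a totally real field $F$, by constructing a suitable lift to characteristic zero and proving it modular. He assumes that $l>2$, that $[F(\zeta_l):F]>2$ if $l>3$, that the two characters are distinct at each $v|l$, and in one case that $F_v$ is not too ramified. The level of the companion is not controlled, and weight $1$ is replaced by weight $l$. His method led to the proof of the weight part of Serre's conjecture under the Taylor--Wiles hypothesis (\cite{BLGG}, \cite{GLS}). Under that hypothesis, for odd $l$ and distinct characters, mod $l$ companions of parallel weight one were constructed in \cite{GK} and \cite{Kas}.

Less is known when the coefficients are not a field. Adibhatla and Manoharmayum \cite{AM} construct companions modulo $l^n$, assuming among other things that $l$ is odd and unramified in $F$, that the level is squarefree and that the residual image is large. For $F=\Q$ and $l>2$, Calegari and Geraghty \cite{CG} show that minimal deformations unramified at $l$ come from torsion forms of weight one. Dimitrov and Wiese \cite{DW} expect the same over any $F$; the converse implication is proved in \cite{DDW}.

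Here we allow any finite local coefficient ring, and the only global hypothesis that we keep from \cite{Gee} is the irreducibility of the residual representation. Over such a ring it is not enough to find one modular lift: we need a whole deformation ring to be a quotient of a Hecke algebra. We show that the relevant local deformation rings are Cohen--Macaulay, and that the global ring is finite with modular points, without any Taylor--Wiles hypothesis. It is then flat, and a theorem of Newton and Thorne \cite{NT} identifies its generic fibre. We remove the auxiliary level using $q$-expansions, and reach weight one by studying how $T_v$ acts on poles along the non-ordinary locus.

Many of the ideas come from elsewhere. The passage from Cohen--Macaulay local rings to flat global rings is due to B\"ockle \cite{Kha} and Snowden \cite{Sno}; Proposition \ref{cm} extends calculations in \cite{Sno}, using a form of the ordinary condition of \cite{CS}. Section \ref{lifting} follows the strategy of Skinner and Wiles (\cite{SW1}, \cite{SW2}; see also \cite{All1}, \cite{Pan}), with the twisting device of Khare and Wintenberger \cite{KW}. Adding Steinberg places and removing them afterwards goes back to \cite{Kha}, and is used to avoid hypotheses on the residual image in \cite{Tho2} and \cite{DT}; their use in bounding a degenerate locus is from \cite{Tho1}. Adjoining both roots of a Hecke polynomial is the ``doubling'' of \cite{Wie} and \cite{CG}.

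\section{Statement of the main results}

Let $l$ be any prime and $F$ a totally real field of degree $d$. Let $E/\Q_l$ be finite, with ring of integers $\cO$, uniformiser $\varpi$ and residue field $\F$; we enlarge $E$ whenever convenient. Throughout, $A$ is an Artinian local $\cO$-algebra with residue field $\F$. We write $\epsilon$ for the cyclotomic character, $\Frob_v$ for an arithmetic Frobenius, and $\unr(\alpha)$ for the unramified character of $G_v$ with $\Frob_v\mapsto\alpha$. All representations are continuous.

For $\n$ prime to $l$, let $S_k(\n;A)$ be the module of geometric (Katz) Hilbert cusp forms over $A$ of parallel weight $k$ and level $U_1(\n)$, as in \cite{DW}. If $U_1(\n)$ is not sufficiently small, this means the $U_1(\n)$-invariant forms of a smaller level. A form $g$ is determined by its $q$-expansion $\sum c(\fa,g)[\fa]$, a formal sum over non-zero ideals. We call $g$ an \emph{eigenform} of character $\psi$ if the diamond operators act on it by a character $\psi$ of the narrow ray class group modulo $\n$, and
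\[
\sum_\fa c(\fa,g)[\fa]=\prod_{v|\n}\bigl(1-c(v,g)[v]\bigr)^{-1}\prod_{v\nmid\n}\bigl(1-c(v,g)[v]+\psi(v)\N v^{k-1}[v]^2\bigr)^{-1}.
\]
An eigenform has a semisimple residual representation $\rb_g$. If this is absolutely irreducible, there is a representation $\rho_g:G_F\to\GL_2(A)$ with determinant $\epsilon^{k-1}\psi$ and with $\tr\rho_g(\Frob_v)=c(v,g)$ for $v\nmid l\n$.

Suppose that $k\ge2$. We call $g$ \emph{ordinary} if $c(v,g)$ is a unit for all $v|l$. Then $X^2-c(v,g)X+\psi(v)\N v^{k-1}$ has a unique unit root $\alpha_v$, and we put
\[
\psi_{v,1}=\unr(\psi(v)/\alpha_v),\qquad\psi_{v,2}=\unr(\alpha_v).
\]
We say that $g$ is \emph{split} at $v$ if $\rho_g|_{G_v}\simeq\epsilon^{k-1}\psi_{v,1}\oplus\psi_{v,2}$, and \emph{distinguished} at $v$ if these two characters differ modulo $\m_A$.

Call $k'\ge1$ a \emph{companion weight} if $\epsilon^{k+k'-2}:G_F\to A^\times$ is trivial. If $l^nA=0$, this holds whenever $k+k'\equiv2\pmod{l^{n-1}(l-1)}$. A \emph{companion} of $g$ of weight $k'$ is an eigenform $g'\in S_{k'}(\n;A)$ of character $\psi$ with
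\[
c(v,g')=\N v^{k'-1}c(v,g)\quad(v\nmid l),\qquad c(v,g')=\psi(v)\alpha_v^{-1}+\N v^{k'-1}\alpha_v\quad(v|l).
\]
In particular $\rho_{g'}\simeq\rho_g\otimes\epsilon^{k'-1}$.

Finally, a character $\chi$ is a \emph{weak quotient} of a two-dimensional representation $\rho$ of a group $G$ if all $2\times2$ minors vanish in the two-rowed matrix formed by the blocks $\rho(\sigma)-\chi(\sigma)$, $\sigma\in G$. This says that the coinvariants of $\rho\otimes\chi^{-1}$ have zero Fitting ideal. A quotient is a weak quotient. The converse holds over a field, and over a local ring if $\rb$ is not scalar, because the coinvariants are then cyclic.

\begin{thm}\label{main}
Let $g\in S_k(\n;A)$ be an ordinary eigenform with $k\ge2$ and $\rb_g$ absolutely irreducible, and let $k'\ge1$ be a companion weight.
\begin{enumerate}
\item If $g$ is split at every $v|l$, then $g$ has a companion of weight $k'$ and level $\n$.
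\item If $g$ has a companion of weight $k'$, then $g$ is split at every $v|l$ at which it is distinguished.
\item If $k'\ge3$, a companion exists if and only if $\epsilon^{k-1}\psi_{v,1}$ is a weak quotient of $\rho_g|_{G_v}$ for all $v|l$. If $k'=1$, a companion exists if and only if $\rho_g$ is unramified at all $v|l$.
\end{enumerate}
\end{thm}

Irreducibility cannot be dropped. For $\Delta$ modulo $691$ we have $\rb=1\oplus\epsilon^{11}$. A cuspidal companion of weight $680$ and level one would force $691$ to divide $B_{680}$, whereas the irregular indices of $691$ are $12$ and $200$.

We deduce Theorem \ref{main} from the next result. Call $\rb$ \emph{ordinarily modular} if it comes from a cuspidal eigenform in characteristic zero, of parallel weight $2$ and any level, which is nearly ordinary at all $v|l$.

\begin{thm}\label{class}
Let $\rho:G_F\to\GL_2(A)$ have absolutely irreducible reduction $\rb$. Let $k\ge1$, let $\n$ be prime to $l$, let $\psi$ be an $A$-valued character of the narrow ray class group modulo $\n$, and let $c_v\in A$ be given for $v|l\n$. Consider the following conditions.
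\begin{enumerate}
\item[(a)] $\rb$ is ordinarily modular, $\rho$ is unramified outside $l\n$, and $\det\rho=\epsilon^{k-1}\psi$ is $-1$ on every complex conjugation.
\item[(b)] For $v|\n$, the integer $m_v=\operatorname{ord}_v\n-1-\operatorname{Swan}_v(\rb)$ is non-negative. Either $c_v^{m_v}=0$, or $c_v$ is a unit and $\unr(c_v)$ is a weak quotient of $\rho|_{G_v}$.
\item[(c)] Let $v|l$. If $k\ge2$, then $X^2-c_vX+\psi(v)\N v^{k-1}$ has a unit root $\alpha_v$, and $\unr(\alpha_v)$ is a weak quotient of $\rho|_{G_v}$. If $k=1$, then $\rho$ is unramified at $v$ and $\tr\rho(\Frob_v)=c_v$.
\end{enumerate}
These conditions hold if $\rho=\rho_g$ and $c_v=c(v,g)$ for an eigenform $g\in S_k(\n;A)$ of character $\psi$, assumed ordinary if $k\ge2$. Conversely, suppose that they hold, and if $k=2$ suppose also that $\unr(\alpha_v)$ is a direct summand of $\rho|_{G_v}$ for all $v|l$. Then such a $g$ exists.

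If moreover $k\ge2$ and $A=\F$, then $\rho$ and the $c_v$ for $v|l$ come from an eigenform in characteristic zero of weight $k$ and level prime to $l$.
\end{thm}

For $k\ne2$ this is an integral ``$R=\T$'' theorem. For $k=1$ it gives the statement expected in \cite{DW}. The last assertion shows that our results contain Theorem 2.1 of \cite{Gee}. We do not treat non-parallel weights.

\section{Deformation rings}

Fix an absolutely irreducible $\rb:G_F\to\GL_2(\F)$ with all its eigenvalues in $\F$. Let $B$ be a complete noetherian local $\cO$-algebra with residue field $\F$, and $\delta:G_F\to B^\times$ a finitely ramified, totally odd lift of $\det\rb$. Let $R_v^\square$ be the $B$-algebra classifying lifts of $\rb|_{G_v}$ with determinant $\delta$. Put $d_v=[F_v:\Q_l]$ if $v|l$, and $d_v=0$ at other finite places. We say that a local $B$-algebra is \emph{CM of dimension $n$ over $B$} if it is flat and its closed fibre is Cohen--Macaulay of dimension $n$.

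\begin{prop}\label{cm}
Let $v$ be finite, let $W$ be a power series ring in $w$ variables over $B$, and let $\chi:G_v\to W^\times$ lift a quotient of $\rb|_{G_v}$. Let $R(\chi)$ be the quotient of $R_v^\square\widehat\otimes_BW$ over which $\chi$ is a weak quotient, and put $\gamma=\delta\chi^{-2}$.
\begin{enumerate}
\item If $\gamma\not\equiv\epsilon\pmod{\m_BW}$, then $R(\chi)$ is CM of dimension $w+d_v+2$ over $B$.
\item If $\gamma=\epsilon$, then $R(\chi)$ is CM of dimension $w+d_v+3$ over $B$.
\end{enumerate}
\end{prop}

\begin{proof}
Twisting by $\chi^{-1}$, we may suppose that $\chi=1$ and that the determinant is $\gamma$. Put $h=\dim\HH^2(G_v,\F(\gamma))\le1$ and $n=d_v+1+h$. By local duality and the Euler characteristic formula, the cochains of $W(\gamma)$ of positive degree are represented, compatibly with base change, by a complex $W^n\to W^h$. So the $1$-cocycles are the zeros of a linear form $\lambda$ in $n$ variables. If $h=0$ then $\lambda=0$. If $h=1$, the coefficients of $\lambda$ generate the same ideal as the elements $\gamma(\sigma)-\epsilon(\sigma)$.

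If $\rb|_{G_v}$ is not scalar, a point of $R(\chi)$ has a unique stable line with trivial quotient. So $R(\chi)$ is a power series ring in one variable over a completion of $W[b_1,\dots,b_n]/(\lambda)$, and both assertions follow.

Otherwise $\rb|_{G_v}$ is trivial. All lifts then factor through the maximal pro-$l$ quotient of $G_v$, which has $n$ generators $\sigma_i$ and $h$ relations. Write $X_i=\rho(\sigma_i)-1$. Let $P$ be the polynomial ring over $W$ in the entries of the $X_i$, modulo the $2\times2$ minors of $(X_1|\cdots|X_n)$ and the $n$ equations $\tr X_i=\gamma(\sigma_i)-1$. Its completion $\widehat P$ at the origin is the analogue of $R(\chi)$ for the free pro-$l$ group.

The determinantal ring is CM of dimension $2n+1$ over $W$ \cite{HE}. The minors of $n$ traceless blocks are the standard equations of a rational normal scroll, so the closed fibre of $P$ is the normal domain
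\[
\bigoplus_{j\ge0}\HH^0\bigl(\PP^1\times\PP^{n-1},\cO(2j,j)\bigr),
\]
of dimension $n+1$. Hence the trace equations form a regular sequence, $\widehat P$ is CM of dimension $n+1$ over $W$, and $\widehat P/\m_B$ is a domain. This settles the case $h=0$.

In case (2) we may assume that $W=\cO$. Then $\widehat P$ is a domain, and each of its $\overline\Q_l$-points is conjugate to an upper triangular representation. Since $\lambda=0$, these all satisfy the relation, so $R(\chi)=\widehat P$.

There remains case (1) with one relation $r$. Let $Y\subset\PP^1_P$ be the scheme of lines $\ell$ containing the images of all the $X_i$. It is a torsor under $\cO(-2)^n$ over $\PP^1_W$, so its structure sheaf is filtered with graded pieces $\operatorname{Sym}^j(\cO(2)^n)$. For $i\ge0$ the finite $P$-module $L_i=\HH^0(Y,\cO(i))$ is therefore $W$-flat, with closed fibre $\bigoplus_j\HH^0(\PP^1\times\PP^{n-1},\cO(2j+i,j))$. Thus $\widehat L_0=\widehat P$, and $\widehat L_2$ is generated by the three quadratic monomials on $\PP^1$. As $n\ge2$, the K\"unneth formula shows that no $\cO(2j+2,j)$ with $j\in\Z$ has cohomology in degrees $1,\dots,n-1$. So $\widehat L_2/\m_B$ is maximal Cohen--Macaulay of rank one over $\widehat P/\m_B$.

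On $Y$, the endomorphism $\rho(r)-1$ kills $\ell$ and has image in $\ell$, so it is a section $s$ of $\cO(-2)$. Up to sign, its entries are the products of $s$ with the quadratic monomials. Hence $R(\chi)$ is the cokernel of $s:\widehat L_2\to\widehat P$. This map is non-zero modulo $\m_B$, because $\lambda$ is, so it is injective modulo $\m_B$. Its cokernel is therefore CM of dimension $w+n$ over $B$.
\end{proof}

We will use the following local conditions.

\begin{itemize}
\item Ord. Take $\chi=\unr(\alpha)$ to be a universal unramified lift, so that $w=1$. The ring $R^{\mathrm{Ord}}=R(\chi)$ is CM of dimension $d_v+3$ over $B$.

\item St. Suppose that $\delta\epsilon^{-1}$ is unramified at $v$. Put $z=\alpha^2-\delta\epsilon^{-1}(\Frob_v)$, and suppose that $z$ is not a unit. Applying Proposition \ref{cm}(2) over a local factor of $B[\alpha]/(z)$, we see that $R^{\mathrm{St}}=R^{\mathrm{Ord}}/(z)$ is CM of dimension $d_v+3$ over $B$.

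\item BT. Suppose that $v|l$ and that $\delta\epsilon^{-1}$ is unramified at $v$. Put $R^{\mathrm{BT}}=R^{\mathrm{Ord}}/\operatorname{Ann}(z)$. As a module this is the kernel of $R^{\mathrm{Ord}}\to R^{\mathrm{Ord}}/(z)$. So it commutes with base change in $B$, and if non-zero it is CM of dimension $d_v+3$ over $B$.

Every lift having $\chi$ as a direct summand is a point of $R^{\mathrm{BT}}$. Indeed it lifts to a conjugate of $\delta\chi^{-1}\oplus\chi$ over a power series ring over $W$, in which $z$ is not a zero divisor.

The points of $R^{\mathrm{BT}}$ in characteristic zero are crystalline. This is clear where $z\ne0$. Near a point with $z=0$ the lift is not scalar, so $R^{\mathrm{Ord}}[1/l]$ is formally smooth over the hypersurface $\lambda=0$. Here $\lambda=z\lambda'$, and $\lambda'$ has a unit coefficient. So $R^{\mathrm{BT}}[1/l]$ is defined by $\lambda'=0$, and $z\ne0$ on a dense subset. The crystalline locus is closed by \cite{Kis2}.

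\item Nil. Suppose that $v\nmid l$ and $m\ge1$. Then $R_v^\square[\alpha]/(\alpha^m)$ is CM of dimension $3$ over $B$. Indeed $R_v^\square$ has a presentation with three more generators than relations. Its closed fibre has dimension at most $3$, as one sees by unramified twisting, since without the determinant condition the dimension is $4$ \cite[Theorem 2.5]{Sho}.

\item NO. Suppose that $v|l$, $B=\cO$, $\rb|_{G_v}=1$ and $\delta|_{G_v}=\epsilon$. Take $\chi$ to be the universal lift of the trivial character which is trivial on the roots of unity of $F_v$, so that $w=d_v+1$. Then $R(\chi)$ is CM of dimension $2d_v+3$ over $\cO$.

\item $\infty$. If $v$ is infinite, $R_v^\square$ is a completion of the quadric $a^2+bc=1$ of matrices with trace $0$ and determinant $-1$. It is CM of dimension $2$ over $B$.
\end{itemize}

\begin{lemma}\label{normal}
Let $B=\cO$. Consider finitely many rings, each of which is of type NO with $d_v\ge2$, or of type $\infty$, or formally smooth, or equal to $R(1)$ at a place $v\nmid l$ with $\rb|_{G_v}=1$ and $\delta|_{G_v}=\epsilon$. Their completed tensor product is a normal domain.
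\end{lemma}

\begin{proof}
The product is Cohen--Macaulay and flat over each factor. By the criteria of Serre and Jacobi, it suffices to show that in each factor the fibre of $\widehat\Omega_{/\cO}$ exceeds the relative dimension only in codimension at least two. We test this at primes of dimension one, by counting first order lifts.

For $R(1)$ the lift is scalar only at the closed point, and elsewhere the line and the cocycle contribute $1+2$. For NO, if the lift is not scalar and $\gamma\ne\epsilon$, the line, the character and the cocycle contribute at most $1+(d_v+1)+(d_v+1)$. On the remaining locus $\chi^2\in\{1,\epsilon\}$. Using $\widehat P$, this locus has dimension at most $d_v+4$, hence codimension at least $d_v$. The quadric is smooth away from the closed point.
\end{proof}

The group $\rb(G_{F(\zeta_l)})$ contains an element with distinct eigenvalues. Otherwise its projective image would be a normal $l$-subgroup of that of $\rb$ with cyclic quotient, contradicting irreducibility. So there are infinitely many \emph{Taylor--Wiles places}: places $u$ with $\N u\equiv1\pmod l$, unramified for $\rb$ and $\delta$, at which $\rb(\Frob_u)$ has distinct eigenvalues. At such a place every lift is a sum of two tame characters.

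\begin{lemma}\label{pres}
Let $T$ be a finite set of places containing those above $l\infty$ and those ramified for $\rb$ or $\delta$. Let $u\notin T$ be a finite place. Let $R^\square$ classify deformations of $\rb$ with determinant $\delta$, unramified outside $T\cup\{u\}$, with a framing at each $v\in T$. Then for some $r$,
\[
R^\square\simeq\bigl(\widehat\otimes_{v\in T}R_v^\square\bigr)[[X_1,\dots,X_{r+|T|-1}]]/(f_1,\dots,f_r).
\]
Also $R^\square$ is a power series ring in $4|T|-1$ variables over the unframed ring.
\end{lemma}

\begin{proof}
This is the argument of \cite[\S4.1]{Kis1}. The relative tangent and obstruction spaces are $\HH^1$ and $\HH^2$ of the mapping fibre of
\[
C^\bullet(G_{T\cup\{u\}},\ad^0\rb)\to\bigoplus_{v\in T}C^\bullet(G_v,\ad^0\rb),
\]
with $\ad^0\rb$ replaced by $\ad\rb$ in each $C^0$. By Poitou--Tate duality there is no cohomology above degree $2$; this uses $u\notin T$. The Euler characteristic formulas then give $h^1-h^2=|T|-1$.
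\end{proof}

\section{Lifting theorems}\label{lifting}

\begin{thm}\label{mlt}
Suppose that $\rb$ is absolutely irreducible and ordinarily modular. Let $k\ge2$, and let $\delta=\epsilon^{k-1}\psi$ be totally odd, with $\psi:G_F\to\cO^\times$ of finite order and unramified above $l$. Let $\rho$ be a finitely ramified lift of $\rb$ to $\cO$ or to $\F[[t]]$ with determinant $\delta$. Assume that $\rho$ satisfies Ord at every $v|l$, and St at some $v_0\nmid l$. In the first case $\rho$ is modular, and in the second it has finite image.
\end{thm}

An \emph{allowable base change} is a tower of soluble totally real extensions which does not change the image of $\rb$. We may prescribe its completions at finitely many places \cite[Lemma 4.1.2]{CHT}. Let $\psi_0$ be the character of a nearly ordinary weight $2$ form giving rise to $\rb$. After an allowable base change we may assume that:
\begin{itemize}
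\item $d$ is even, $d\ge6$, and $d_v\ge2$ for all $v|l$;
\item $\rb$ and $\psi_0$ are unramified at all finite places, and trivial at all $v|l$;
\item away from $l$, the form is Steinberg on a set $\Sigma_0$ and unramified elsewhere, and $\rb$ and $\psi_0$ are trivial on $\Sigma_0$.
\end{itemize}
Here and below Steinberg means untwisted Steinberg. The letter $\Sigma$ always denotes a finite set of finite places, prime to $l$, at which $\rb$ and $\psi_0$ are trivial. After a base change we replace it by the set of places above it.

Let $R_\Sigma^+$ classify deformations of $\rb$ with determinant $\epsilon\psi_0$, unramified outside $\Sigma$ and $l$, having $1$ as a weak quotient at each $w\in\Sigma$, and equipped with a weak quotient $\chi_v$ at each $v|l$. Let $R_\Sigma$ be the quotient on which each $\chi_v$ is trivial on the roots of unity of $F_v$. The $\chi_v$ make these rings algebras over $\Lambda=\cO[[1+l^3(\cO_F\otimes\Z_l)]]$, a power series ring in $d$ variables.

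Let $\cY_\Sigma\subset\Spec R_\Sigma^+$ be the closure of the points given by nearly ordinary weight $2$ forms of character $\psi_0$ which are Steinberg on $\Sigma$ and unramified at the other places prime to $l$. Let $\cX_\Sigma$ be the closure of those which lie in $\Spec R_\Sigma$. Both are preserved by base change. Some allowable base change carries all of $\cY_\Sigma$ into $\cX_\Sigma$, because the norm from a sufficiently large unramified extension of $F_v$ kills the $l$-power roots of unity.

We recall what we need from Hida theory (\cite{Hid2}; see \cite[\S2]{All1} for $l=2$). Let $|\Sigma|$ be even, and let $D$ be the definite quaternion algebra ramified at $\Sigma$. Consider $\cO$-valued forms on $D^\times$ of weight $2$ and character $\psi_0$, invariant under $D_w^\times$ for $w\in\Sigma$ and unramified at the other places prime to $l$. At $l$, take as level the matrices which are upper triangular with equal diagonal entries modulo $l^a$.

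For $a\ge3$ all stabilisers are central: a non-central element of finite order modulo $F^\times$ has $\tr^2/\det-4=(\zeta-1)^2/\zeta$ for a root of unity $\zeta\ne1$, and this is not divisible by $l^3$. Let $M$ be the inverse limit over $a$ of the duals of the ordinary parts, localised at $\rb$. Then $M$ is an $R_\Sigma^+$-module which is finite free over $\Lambda$, with support $\cY_\Sigma$. So $\cX_\Sigma$ is a union of components of $\cY_\Sigma$, each of dimension $d+1$. The same construction works at other levels prime to $l$, and the modules are then also free over any $l$-group of diamond operators.

A prime $x$ of $R_\Sigma$ is \emph{dihedral} if $\rho_x$ is induced from a quadratic extension $K/F$. Then $\rb$ is also induced from $K$, so there are finitely many possible $K$. The dihedral locus is closed, being defined for each $K$ by the vanishing of traces outside $G_K$. We call $x$ \emph{large} if it has dimension one and $\rho_x$ is absolutely irreducible on every open subgroup. A prime of dimension one which is neither large nor dihedral has finite projective image. This is impossible in characteristic $l$, since the traces would be constant. It is impossible in characteristic zero if $\Sigma\ne\emptyset$.

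\begin{prop}\label{patch}
Let $|\Sigma|$ be even, and let $x\in\cX_\Sigma$ be large. Then every irreducible component of $\Spec R_\Sigma$ through $x$ lies in $\cX_\Sigma$.
\end{prop}

\begin{proof}
Enlarging $\cO$, we regard $x$ as a point with values in $\cO_x=\cO$ or $\F[[t]]$. Let $\pi$ be a uniformiser of $\cO_x$, let $\kappa$ be its fraction field, and write $\ad=\ad\rho_x$. Choose a finite set $T$ containing $\Sigma$ and the places above $l\infty$, such that the ring of $T$-integers is principal. At the extra places we impose the unramified condition. By Lemma \ref{normal} the product $R_\loc$ of the local rings at $T$ is a normal domain, of dimension $1+3|T|+d$.

\emph{Step 1: Frobenius elements.} Let $H\subset G_F$ fix all $l$-power roots of all $T$-units. Let $H^{\mathrm{reg}}$ be the set of $\sigma\in H$ for which $\rb(\sigma)$ has distinct eigenvalues. It is non-empty, since $H$ contains the prime-to-$l$ part of every element of $G_{F(\zeta_l)}$. Put $H_1=H\cap\ker\rb$. As $G_F/H_1$ is virtually soluble and $x$ is large, $\rho_x|_{H_1}$ is absolutely irreducible. In particular there is $\sigma_0\in H^{\mathrm{reg}}$ with $\tr\rho_x(\sigma_0)\ne0$.

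Let $\phi$ be a cocycle of $G_T$ in $\ad(1)\otimes\kappa$ with $\phi(\sigma)\in(\sigma-1)(\ad\otimes\kappa)$ for all $\sigma\in H^{\mathrm{reg}}$. It defines a first order deformation of $\rho_x|_H$ whose trace and determinant are constant on $\sigma_0H_1$. The determinant is then constant on $H_1$. So is the trace, by the identity
\[
\tr(\sigma_0)\tr(\tau)=\tr(\sigma_0\tau)+\det(\tau)\tr(\sigma_0\tau^{-1}).
\]
Thus $\phi|_{H_1}$ is a coboundary \cite{Car2}. By inflation and restriction, the class of $\phi$ comes from the scalars, that is, from $\HH^1(G_T,\kappa(1))$. By Kummer theory this space has dimension $|T|-1+e$, where $e=1$ if $\kappa$ has characteristic $2$ and $e=0$ otherwise. We can therefore choose $\sigma_1,\dots,\sigma_s\in H^{\mathrm{reg}}$ such that
\begin{equation}\label{dual}
\rank\ker\Bigl(\HH^1(G_T,\ad(1))\to\bigoplus_i\ad/(\sigma_i-1)\ad\Bigr)\le|T|-1+e.
\end{equation}

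\emph{Step 2: tangent spaces.} For each $N\ge1$ choose a set $Q_N=\{u_1,\dots,u_s\}$ of Taylor--Wiles places as follows. We require $\Frob_{u_i}$ to agree with $\sigma_i$ on the $l^N$-th roots of the $T$-units, on $\rho_x\bmod\pi^N$, and on all cocycles of $G_T$ in $\ad(1)/\pi^m$ for $m\le N$.

Let $R_N^+$ be the $T$-framed analogue of $R_\Sigma^+$ in which ramification is allowed at $Q_N$ and \emph{the determinant is fixed only at the places of $T$}. Let $R_N$ be its quotient analogous to $R_\Sigma$; it is an $R_\loc$-algebra. Let $m\le N$ and $V=\ad/\pi^m$, and write $h^i$ for lengths of cohomology groups. The $R_\loc$-derivations $R_N\to\cO_x/\pi^m$ form a module of length
\[
\operatorname{length}\ker\Bigl(\HH^1(G_{T\cup Q_N},V)\to\bigoplus_{v\in T}\HH^1(G_v,V)\Bigr)+\sum_{v\in T}h^0(G_v,V)-h^0(G_F,V).
\]
By the Greenberg--Wiles formula this equals
\[
\operatorname{length}\ker\Bigl(\HH^1(G_T,V(1))\to\bigoplus_iV/(\sigma_i-1)V\Bigr)-h^0(G_F,V(1))+2sm.
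\]
We have $h^0(G_F,V(1))\ge em$, and the groups $\HH^i(G_T,\ad(1))$ are finitely generated. So by \eqref{dual} the length is at most
\begin{equation}\label{tangent}
bm+C,\qquad b=2s+|T|-1,
\end{equation}
with $C$ independent of $m$ and $N$. Taking $m=1$ bounds the number of generators of $R_N$, and hence of $R_N^+$.

\emph{Step 3: modules.} Let $\Delta\simeq(\Z/l^N)^s$ be the product of the quotients of order $l^N$ of the multiplicative groups of the residue fields at $Q_N$. Let $M_N$ be the usual Taylor--Wiles analogue of $M$, localised at one eigenvalue of each $\rb(\Frob_{u_i})$. It is free over $\Lambda[\Delta]$ with coinvariants $M$.

By class field theory there is a character $\theta:G_{T\cup Q_N}\to\Delta$ which is trivial at $T$ and is the natural map on inertia at $Q_N$. Put
\[
M'_N=(M_N\otimes_\cO\cO[\Delta])[[Z_1,\dots,Z_{4|T|-1}]],
\]
where the $Z_j$ are the framing variables. We let $R_N^+$ act through the twist by $\theta$ of the representation attached to $M_N$.

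Let $S=\Lambda[[Z_j]][[\Z_l^s\times\Z_l^s]]$, and let $a_i,a'_i$ be the generators of the two copies of $\Z_l^s$. Then $M'_N$ is free of fixed rank over $S/(a_i^{l^N}-1,(a_i')^{l^N}-1)$. Let $S'\subset S$ be the power series ring over $\Lambda$ in the $Z_j$ and the $2s$ elements $a_i^{\pm1}a'_i-1$, and let $\mathfrak b$ be the ideal generated by these variables. Then $S$ is finite free over $S'$. The two inertial characters at each $u_i$ make $R_N^+$ an $S'$-algebra, compatibly with the actions on $M_N'$. Since the ring of $T$-integers is principal, $R_N^+/\mathfrak b=R_\Sigma^+$.

The module $M'_N/\mathfrak b$ is $\Lambda$-free and surjects onto $M$. At finite level, its eigensystems are twists $f\otimes\eta$, with $\eta$ a character of $\Delta$, which are unramified at $Q_N$. Taking determinants gives $\eta^2=1$, so $f\otimes\eta$ is a point of $\cY_\Sigma$. Hence the ideal of $\cY_\Sigma$ kills $M'_N/\mathfrak b$.

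\emph{Step 4: patching.} Take ultraproducts over $N$ of the finite quotients of these objects, and pass to the inverse limit. We obtain a complete noetherian local $S'$-algebra $R_\infty^+$ with $R_\infty^+/\mathfrak b=R_\Sigma^+$, its quotient $R_\infty$ over $R_\loc$, and an $R_\infty^+$-module $M'_\infty$ which is finite free over $S'$. The support of $M'_\infty$ meets $V(\mathfrak b)$ in $\cY_\Sigma$. Each of its components has dimension
\[
\dim S'=d+4|T|+2s=\dim R_\loc+b.
\]
Choose a component $Y$ containing a component of $\cX_\Sigma$ through $x$. The values of the $\chi_v$ on roots of unity are locally constant in characteristic zero, so $Y\subset\Spec R_\infty$.

By \eqref{tangent}, $\widehat\Omega_{R_\infty/R_\loc}\otimes\kappa$ is spanned by the differentials of $b$ elements. They define a map
\[
R_\loc[[X_1,\dots,X_b,t]]\to R_\infty[[t]].
\]
Extend $x$ by $t\mapsto\pi$, so that both rings surject onto $\cO_x$. After localising and completing at the kernels, the map is surjective on residue fields and on cotangent spaces, so it is surjective. The source is a domain of dimension $\dim S'$, by normality and excellence. The target has at least this dimension, because of $Y$. So the map is an isomorphism, and $Y$ is the only component of $\Spec R_\infty$ through $x$.

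A component of $\Spec R_\Sigma$ through $x$ is therefore a component of $Y\cap V(\mathfrak b)$. It lies in $\cY_\Sigma$ and has dimension at least $d+1$, so it is a component of $\cX_\Sigma$.
\end{proof}

\begin{lemma}\label{level}
Let $x\in\cY_{\Sigma_1}$ have dimension at most one, and suppose that it is also a point of $R^+_{\Sigma_2}$. If $x$ has characteristic zero, assume that $\Sigma_1\cap\Sigma_2\ne\emptyset$. Then $x\in\cX_{\Sigma_2}$ after an allowable base change.
\end{lemma}

\begin{proof}
We first reduce to the case $\Sigma_1\subset\Sigma_2$.

Suppose that $x$ has characteristic $l$; here we follow \cite{SW1}. We may assume that $\N w\equiv1\pmod{l^2}$ for $w\in\Sigma_1$. Take the definite algebra split at all finite places, with Iwahori level at $\Sigma_1$. By Jacquet--Langlands, $x$ lies in the support of its Hida module. Modulo $\varpi$, this module does not change if each Iwahori subgroup is made to act through a character of order $l^2$ of the ratio of the diagonal entries. The new module is $\Lambda$-free, so $x$ lies in the closure of a set of forms which are principal series of a fixed inertial type on $\Sigma_1$. After a base change, $x\in\cY_\emptyset$.

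Suppose that $x$ has characteristic zero; here we use Mazur's principle. Fix $w_0\in\Sigma_1\cap\Sigma_2$ and $w\in\Sigma_1\setminus\Sigma_2$. Then $\rho_x$ is unramified at $w$, with Frobenius eigenvalues $1$ and $\N w$. Take the quaternion algebra ramified at $w_0$ and at all infinite places but one. Let $J_a$ be the Jacobian of its Shimura curve with maximal level at $w_0$, Iwahori level on $\Sigma_1\setminus\{w_0\}$, and our usual level $l^a$. Let $J$ be the ordinary part of $\varinjlim J_a[l^\infty]\otimes\cO$, localised at $\rb$. Its Pontryagin dual $J^\vee$ is finite over $\Lambda$. We only use $J^\vee[1/l]$, so we may take its $\psi_0$-part. For the same reason we may shrink the level at an auxiliary place and take invariants afterwards.

The support of $J^\vee$ contains $\cY_{\Sigma_1}$, so its fibre $V$ at $x$ is non-zero. By the Eichler--Shimura relation and \cite{BLR}, $V$ is a sum of copies of $\rho_x$, up to duality and a twist unramified at $w$. Hence $V$ is a quotient of $(J^{I_w})^\vee$.

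We use the following facts about the reduction at $w$ (\cite{Car1}; see also \cite{Jar}, \cite{Raj}). The curve is semistable, and its special fibre is two copies of the curve of level prime to $w$, crossing at the supersingular points. The component group of $J_a$ is Eisenstein. On the torus, $\Frob_w^2$ acts through $\N w^2$ and a central element. Thus $J^{I_w}$ is an extension of two copies of the module of level prime to $w$ by a toric part. The centre acts through a finite group independent of $a$, so a fixed power of $\Frob_w$ is scalar on the toric part.

No power of $\Frob_w$ is scalar on $V$, so $x$ lies in the support of the module of level prime to $w$. Consider a component of that support through $x$. At each place of $\Sigma_1\setminus\{w\}$ it is generically unramified or an unramified quadratic twist of Steinberg, and the twist is trivial by the shape of $\rho_x$. So $x\in\cY_{\Sigma'}$ with $w_0\in\Sigma'\subset\Sigma_1\setminus\{w\}$. Repeating this completes the reduction.

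We now raise the level, as in \cite[\S3.5]{Kis3}. Let $w\in\Sigma_2\setminus\Sigma_1$. A quadratic base change split on $\Sigma_1$ and inert on $\Sigma_2\setminus\Sigma_1$ makes $|\Sigma_1|$ even. Let $M$ be the module for $\Sigma_1$, and $M^w$ its analogue with Iwahori level at $w$. Consider the degeneracy maps
\[
M^2\xrightarrow{\ i\ }M^w\xrightarrow{\ j\ }M^2.
\]
By Ihara's lemma, which here is strong approximation, $j$ is surjective. The spaces of forms are self-dual because the stabilisers are central, so $i$ is split injective over $\Lambda$. The determinant of $ji$ is $\pm(T_w^2-(\N w+1)^2)$, which vanishes at $x$ but at no classical point. So $\ker j$ and $\operatorname{coker}i$ are $\Lambda$-free with the same support, namely the closure of the $w$-new points. This support contains $x$, since otherwise $ji$ would be an isomorphism at $x$.

A quadratic base change inert on $\Sigma_2\setminus\Sigma_1$ removes the possible twist at $w$, and gives $x\in\cY_{\Sigma_1\cup\{w\}}$. The number of places still to be added has dropped by one. By induction $x\in\cY_{\Sigma_2}$, and one more base change gives $x\in\cX_{\Sigma_2}$.
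\end{proof}

Suppose that $\rb$ is induced from $K$. Let $\Gamma_K(\Sigma)$ be the maximal torsion-free abelian pro-$l$ quotient of $G_K$ which is unramified outside $l$, split above $\Sigma$, and inverted by $\Gal(K/F)$. Call $\Sigma$ \emph{sufficient} if $\rank\Gamma_K(\Sigma)\le d-3$ for every such $K$. By class field theory, $d-\rank\Gamma_K(\Sigma)$ is the dimension of the span of the logarithms of the $\Sigma$-units of $K$ in the minus part of $K\otimes\Q_l$. So sufficiency is preserved by allowable base change.

\begin{prop}\label{conn}
If $\Sigma$ is sufficient, $|\Sigma|$ is even and $\cX_\Sigma\ne\emptyset$, then $\cX_\Sigma=\Spec R_\Sigma$.
\end{prop}

\begin{proof}
Let $\mathfrak p$ be a dihedral prime of characteristic $l$. Then $\rho_{\mathfrak p}$ is induced from $\overline\xi\xi$, with $\overline\xi$ constant and $\xi$ valued in the torsion-free group $1+\m_{R_\Sigma/\mathfrak p}$. The determinant is constant and the image at each $w\in\Sigma$ is unipotent, so $\xi$ factors through $\Gamma_K(\Sigma)$. Hence $R_\Sigma/\mathfrak p$ is finite over $\F[[\Gamma_K(\Sigma)]]$, and has dimension at most $d-3$. It follows that every closed subset of $\Spec R_\Sigma$ of dimension at least $d-1$ contains a large prime of characteristic $l$.

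Apply Lemma \ref{pres} with $u$ a Taylor--Wiles place. Being unramified at $u$ is one equation. So $R_\Sigma$ is the quotient of a complete local domain of dimension $d+4|T|+r$ by $4|T|+r$ elements. Every component of $\Spec R_\Sigma$ therefore has dimension at least $d$; this holds for any $\Sigma$. By Grothendieck's connectedness theorem \cite[Chapter 19]{BS}, if the components are divided into two non-empty classes, their unions meet in dimension at least $d-1$.

As $\dim\cX_\Sigma=d+1$, Proposition \ref{patch} shows that some component lies in $\cX_\Sigma$. If some other component did not, the two classes would meet in a large prime, contradicting Proposition \ref{patch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mlt}]
Suppose first that $\rho$ becomes reducible on an open subgroup. In characteristic zero its projective image is infinite, because of $v_0$. So it is induced from a Hodge--Tate character, which comes from an algebraic Hecke character. Purity then contradicts the condition at $v_0$. In characteristic $l$, either the projective image is finite, or $\rho$ is induced from a character which has finite order on every inertia group. In both cases $\rho$ has finite image. So we may assume that $\rho$ is absolutely irreducible on every open subgroup.

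The character $\delta(\epsilon\psi_0)^{-1}$ is totally even and residually trivial. After an allowable base change it is the square of a residually trivial character $\eta$. (For $l=2$ the obstruction lies in $\operatorname{Br}(F)[2]$ and is trivial at infinity, so a totally real quadratic extension kills it.) After a further base change, $\rho\otimes\eta^{-1}$ defines a large prime $y$ of some $R_\Sigma$, where $\Sigma$ contains the places above $v_0$. Let $C$ be a component through $y$, so that $\dim C\ge d\ge6$. Its dihedral locus $Z_0$ has dimension less than $\dim C$.

Let $L$ be the field cut out by $\rb$ and $\psi_0$. We choose places $w_1,w_2,w_3\notin\Sigma$, prime to $l$ and split in $L$, and put
\[
t_i=\tr\rho^{\mathrm{univ}}(\Frob_{w_i})-1-\N w_i,\qquad Z_i=Z_{i-1}\cap V(t_i).
\]
We require that $t_i$ vanish on no component of $Z_{i-1}$ of dimension at least two. We also require that adding $w_i$ lower the rank of each non-zero group $\Gamma_K(\Sigma\cup\{w_1,\dots,w_{i-1}\})$.

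To arrange this, pick a prime of dimension one and characteristic $l$ on each such component, with associated character $\xi$ as in the previous proof. Then $t_i$ is non-zero there if $\xi(\Frob_{w_i})\ne1$. So both requirements ask that finitely many characters of $G_L$ with infinite image be non-trivial on a Frobenius element. Their kernels are closed and nowhere dense, so $w_i$ exists by Cebotarev's theorem.

The set $\Sigma'=\Sigma\cup\{w_1,w_2,w_3\}$ is sufficient. The locus $C\cap V(t_1,t_2,t_3)$ has dimension at least $\dim C-3$, whereas $\dim Z_3\le\dim C-4$. So it contains a large prime $x$, and $x$ is also a point of $R_{\Sigma'}$.

We now make further allowable base changes, keeping $|\Sigma|$ and $|\Sigma'|$ even by quadratic extensions in which they split. The closed point lies in $\cY_{\Sigma_0}$, so Lemma \ref{level} makes $\cX_{\Sigma'}$ non-empty. Proposition \ref{conn} gives $x\in\cX_{\Sigma'}$, and Lemma \ref{level} then gives $x\in\cX_\Sigma$. The image of $C$ is irreducible and contains $x$ and $y$. So $y\in\cX_\Sigma$ by Proposition \ref{patch}.

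In characteristic $l$ the characters $\chi_v$ of $y$ are unramified, so $y$ lies over the closed point of $\Lambda$. This is impossible, as $\cX_\Sigma$ is finite over $\Lambda$. In characteristic zero, twisting back by $\eta$ gives an ordinary $l$-adic eigenform of parallel weight $k\ge2$. It is classical by Hida's control theorem, and $\rho$ is modular by soluble descent.
\end{proof}

\section{Proofs of the main results}

We use the following standard facts (see \cite{DW}, \cite{Dia1}, \cite{Dia3}, and \cite[\S\S4--5]{Hid1} for the second).
\begin{itemize}
\item The group $\GL_2(\mathbb A_F^{\infty,l})$ acts on the cusp forms over $A$ of all levels prime to $l$, and the $q$-expansion principle holds. In particular it is harmless to enlarge $\cO$. For $v\nmid l$, the operator $V_v$ which multiplies $q$-expansions by $[v]$ is a unit multiple of $\operatorname{diag}(\varpi_v^{-1},1)$.
\item For $k\ge2$, let $\T_k(\n)$ be the algebra generated by all the Hecke and diamond operators on $S_k(\n;\cO)$. It is $\cO$-dual to $S_k(\n;\cO)$, so a homomorphism $\T_k(\n)\to A$ gives an eigenform over $A$.
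\item For sufficiently divisible $m$, a power of the Hasse invariant lifts to a form $h_m$ over $A$ of weight $m$ and $q$-expansion $1$. At a sufficiently small level, and in sufficiently large weight, cusp forms commute with the base change $\cO\to A$.
\end{itemize}

Let $f$ be a newform. For $v|\n$, let $P_{f,v}$ be the characteristic polynomial of $\Frob_v$ on the inertia coinvariants of $\rho_f$, and define $m_v$ from $\rb_f$ as in Theorem \ref{class}. The conductor exponent of $f$ at $v$ is $\operatorname{Swan}_v(\rb_f)+2-\deg P_{f,v}$. It is at most $\operatorname{ord}_v\n$ exactly when $m_v+\deg P_{f,v}\ge1$, and this forces $m_v\ge0$. By the theory of newforms,
\begin{equation}\label{hecke}
\T_k(\n)[1/l]=\prod_f\ \bigotimes_{v|\n}E[U_v]/\bigl(U_v^{m_v}P_{f,v}(U_v)\bigr),
\end{equation}
where $f$ runs over the newforms of level dividing $\n$. Fitting ideals commute with base change. So for a unit $\alpha$ in an $E$-algebra, $\unr(\alpha)$ is a weak quotient of $\rho_f|_{G_v}$ if and only if $P_{f,v}(\alpha)=0$.

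\begin{proof}[Proof of Theorem \ref{class}: necessity]
For $v|l$ let $\alpha_v,\beta_v$ be the roots of the Hecke polynomial of $g$, with $\alpha_v$ a unit. If $k=1$ we adjoin these roots universally to $A$, and work with each local factor of the resulting ring. For large $m$, the operator $T_v$ in weight $k+m$ acts on $q$-expansions as $U_v$. So
\[
\prod_{v|l}\alpha_v^{-1}(T_v-\beta_v)(h_mg)
\]
is an eigenform with $T_v$-eigenvalue $\alpha_v$ for $v|l$, and with the eigenvalues of $g$ elsewhere.

View this form at a sufficiently small level $\n\fa$, with $\fa$ prime to $l\n$. It gives a homomorphism from the subalgebra of $\T_{k+m}(\n\fa)$ generated by the diamond operators and the $T_v$ with $v\nmid\fa$. The relevant local factor of this algebra carries a Galois representation \cite{Car2}. It satisfies (b) by \eqref{hecke}, and has $\unr(\alpha_v)$ as a weak quotient at $v|l$ by \cite[Theorem 2]{Wil}. Indeed these conditions are equations, so they can be checked after inverting $l$. Varying $\fa$ shows that $\rho_g$ is unramified outside $l\n$. By Hida theory (\cite{Wil}, \cite{Hid1}) $\rb_g$ is ordinarily modular.

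This proves everything for $k\ge2$. If $k=1$ and $\sigma\in I_v$, the vanishing of minors gives
\[
\operatorname{adj}(\rho_g(\sigma)-1)\,(\rho_g(\Frob_v)-\alpha_v)=0.
\]
As $1$ and $\alpha_v$ are independent over $A$, we get $\rho_g(\sigma)=1$. In the same way $\det(\rho_g(\Frob_v)-\alpha_v)=0$ gives $\tr\rho_g(\Frob_v)=c(v,g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}: existence for $k\ge2$]
Let $G$ be the formal Euler product which is to be the $q$-expansion of $g$. We make three auxiliary choices, prime to $l\n$ and to each other:
\begin{itemize}
\item an odd rational prime $p$ unramified in $F$;
\item a place $v_0$ whose Frobenius is a complex conjugation in the field cut out by $\rho$ and $\epsilon:G_F\to A^\times$;
\item a Taylor--Wiles place $u$.
\end{itemize}
Let $B$ be the local factor, through which $\psi$ factors, of the group algebra of the narrow ray class group modulo $\n p$ with every complex conjugation set equal to $(-1)^k$. Units congruent to $1$ modulo $p$ have norm $1$, so $B$ is free over $\cO$, and $B[1/l]$ is \'etale. Let $\delta$ be $\epsilon^{k-1}$ times the tautological character.

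For each $v|pv_0$, adjoin to $A$ universal roots $\alpha_v,\beta_v$ of the characteristic polynomial of $\rho(\Frob_v)$. Call the resulting ring $\widetilde A$, and fix a local factor of it. Over this factor $\rho$ satisfies the following conditions:
\begin{itemize}
\item at $v|l$, Ord if $k\ge3$ and BT if $k=2$;
\item at $v|\n$, Ord or Nil (with $m=m_v$), where $\alpha_v=c_v$;
\item at $v|p$, Ord;
\item at $v_0$, St, because $\alpha_{v_0}^2=1=\det\rho(\Frob_{v_0})/\N v_0$.
\end{itemize}
Let $T$ be the set of places dividing $l\n pv_0\infty$. Let $R$ be the $B$-algebra classifying deformations with determinant $\delta$, unramified outside $T\cup\{u\}$, together with elements $\alpha_v$ satisfying these conditions.

The ring $R$ is finite over $B$. Otherwise $R/\m_B$ would have a prime of dimension one. By Theorem \ref{mlt} the traces modulo this prime would be constant, and so would the $\alpha_v$; but these elements generate $R$.

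The product of the local rings is CM of dimension $3|T|$ over $B$. By Lemma \ref{pres}, $R$ is obtained from a ring which is CM of dimension $4|T|-1+r$ over $B$ by imposing $4|T|-1+r$ equations. As $R$ is finite, they form a regular sequence on the closed fibre. Hence $R$ is flat over $B$, and $R\subset R[1/l]$.

Let $R'$ be a local factor of $R[1/l]$, with residue field $E$. By Theorem \ref{mlt} its residual representation is $\rho_f$ for a newform $f$ of weight $k$. By local-global compatibility and genericity, $f$ is special at $v_0$, so it does not have complex multiplication. For any such form, Newton and Thorne prove that $\HH^1_f(F,\ad^0\rho_f)=0$ \cite[Theorem B]{NT}. By genericity this group equals $\HH^1_g(F,\ad^0\rho_f)$ (see \cite{All2}).

At $v|l$ the representation over $R'$ is an extension of an unramified character by an unramified twist of $\epsilon^{k-1}$, so it is semistable \cite{PR}. If the subalgebra of $R'$ generated by traces were larger than $E$, it would map onto the dual numbers and give a non-zero class in $\HH^1_g$. So the representation is $\rho_f\otimes R'$. Also $\rho_f$ is crystalline at $v|l$: for $k\ge3$ because its slopes are $0$ and $k-1$, and for $k=2$ by BT. Hence $f$ has level prime to $l$ (\cite{Kis2}, \cite{Ski}).

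Put $\n'=\n pv_0u^2$ and $\alpha_u=0$. For each $v|\n'$ we have $\alpha_v^{m_v}P_{f,v}(\alpha_v)=0$ in $R'$, where $m_v$ now refers to $\n'$. So $f$ has level dividing $\n'$, and \eqref{hecke} gives a map $\T_k(\n')\to R'$ with $U_v\mapsto\alpha_v$. The product of these maps sends every Hecke and diamond operator into $R$. We obtain
\[
\T_k(\n')\to R,
\]
and hence a homomorphism $\T_k(\n')\to\widetilde A$. This already proves the last assertion of the theorem.

It remains to remove the auxiliary level. Put $c_u=\tr\rho(\Frob_u)$ and $\Pi_u=1-c_uV_u+\psi(u)\N u^{k-1}V_u^2$. We have found an eigenform over $\widetilde A$, of level $\n'$ and character $\psi$, with $q$-expansion
\[
\prod_{v|pv_0}(1-\beta_vV_v)\,\Pi_uG.
\]
The products of distinct $\beta_v$ form an $A$-basis of $\widetilde A$. So $\Pi_uG$ and $V_v\Pi_uG$ both lie in $S_k(\n';A)$ for each $v|pv_0$. Thus $\Pi_uG$ is fixed by $U_1(v)$ and by the lower unipotent matrices of $\GL_2(\cO_{F_v})$, which together generate $\GL_2(\cO_{F_v})$. Hence $\Pi_uG\in S_k(\n u^2;A)$.

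The same holds for a second Taylor--Wiles place $u'$. Let $\mathcal V$ be the module of cusp forms over $A$ of weight $k$ and character $\psi$, with level $U_1(\n)$ away from $u$ and $u'$. Let $\mathcal V_0$ be its $\GL_2(\cO_{F_{u'}})$-invariants. The operator $\Pi_{u'}$ commutes with $\GL_2(F_u)$. It is injective on $\mathcal V_0$, as one sees from a Fourier coefficient whose index has least valuation at $u'$.

Let $y$ be the class of $\Pi_{u'}G$ in $\mathcal V/\Pi_{u'}\mathcal V_0$. It is spherical at $u$, with $T_uy=c_uy$, and $\Pi_uy=0$ because $\Pi_uG\in\mathcal V_0$. On such an eigenvector, $1-\Pi_u$ is the average over the upper unipotent matrices with entry in $\varpi_u^{-1}\cO_{F_u}$. So $y$ is fixed by these matrices, and therefore by $\SL_2(F_u)$. Then $\GL_2(F_u)$ acts on $y$ through the determinant, which gives
\[
\bigl(c_u^2-(\N u+1)^2\psi(u)\N u^{k-2}\bigr)y=0.
\]
The scalar reduces to the discriminant of $\rb(\Frob_u)$, so it is a unit and $y=0$. Thus $\Pi_{u'}G=\Pi_{u'}g$ with $g\in\mathcal V_0$. By injectivity $g$ is spherical at $u$. So $g\in S_k(\n;A)$, and its $q$-expansion is $G$.
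\end{proof}

For weight one we need some geometry. Let $X/\cO$ be the smooth (Pappas--Rapoport) model of the Hilbert modular variety at a sufficiently small level prime to $l$, and let $\omega$ be the bundle of parallel weight one. Fix $v|l$, and let $\pi_1,\pi_2:Y\to X$ be the proper degeneracy maps from Iwahori level at $v$. We use the following results from \cite{ERX}, \cite{Dia1}, \cite{Dia2} and \cite{Dia3}.

\begin{enumerate}
\item[(G1)] The locus of $X_\F$ which is not ordinary at $v$ is a normal crossings divisor $Z=\sum_{i\in\Z/d_v}Z_i$, where the $Z_i$ are the smooth zero loci of the partial Hasse invariants. The partial Frobenius $\Phi:X_\F\to X_\F$ is finite and surjective, and $\Phi^*Z_i=n_iZ_{i-1}$. Here $n_i\in\{1,l\}$, and $n_i=l$ for at least one $i$.
\item[(G2)] $Y$ is flat over $\cO$, and $Y_\F$ is \'etale locally a product of nodes $xy=0$ and a smooth scheme. It contains two copies $Y'$ and $Y''$ of $X_\F$, on which $(\pi_1,\pi_2)$ is $(1,\Phi)$ and $(\Phi,1)$ respectively, up to a diamond operator. Each meets the union of the remaining components in its copy of the reduced divisor $Z$. All other components map into $Z$.
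\item[(G3)] There is a Kodaira--Spencer isomorphism $\tau:\pi_2^*\omega\simeq\pi_1^!\omega$. The operator $T_v$ which it defines, by pullback along $\pi_2$ and trace along $\pi_1$, acts on $q$-expansions as $U_v+\langle v\rangle V_v$.
\end{enumerate}

\begin{prop}\label{poles}
Let $f$ be a section of $\omega$ over the ordinary locus of $X_A$ which is an eigenvector for $T_v$ for every $v|l$. Then $f$ extends to $X_A$.
\end{prop}

\begin{proof}
As $X_A$ is Cohen--Macaulay, it suffices to extend $f$ in codimension one. So we fix $v$, and remove the loci which are non-ordinary at the other places above $l$. These loci and $Z$ are invariant under isogeny. Hence for a finite $\cO$-module $N$, the operator $T_v$ acts on the module of polar parts $\HH^1_Z(X,\omega\otimes N)$, compatibly with its action on sections over $X\setminus Z$.

This module is left exact in $N$. Suppose that $f$ has a non-zero polar part. Multiplying by a suitable element of $A$ makes it non-zero and killed by $\m_A$. We thus obtain a non-zero $P\in\HH^1_Z(X_\F,\omega)$ with $T_vP=cP$ for some $c\in\F$. Let $\mu_i$ be the largest order of pole of $P$ along a component of $Z_i$, so that $\mu=\max\mu_i\ge1$.

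Let $h$ be the canonical section of $\cO(Z)$. By (G1) and (G2), $\pi_1^*h$ vanishes on all components other than those of $Y'$ and $Y''$. It has divisor $Z$ on $Y'$ and $\sum n_iZ_{i-1}$ on $Y''$. Since $Y_\F$ is reduced, $\pi_1^*h=h'+h''$ with $h'$ supported on $Y'$ and $h''$ on $Y''$. The section $h'$ generates the subsheaf of sections supported on $Y'$. As a section of the corresponding subsheaf for $Y''$, $h''$ vanishes to order $n_i-1$ along $Z_{i-1}$.

The correspondences $h'\tau$ and $h''\tau$ therefore factor through $Y'$ and $Y''$, and they give a decomposition
\[
hT_v=T'+T'':\HH^1_Z(X_\F,\omega)\to\HH^1_Z(X_\F,\omega(Z)).
\]
Here $T'$ is $\Phi^*$ followed by an isomorphism $\Phi^*\omega\simeq\omega(Z)$. The operator $T''$ is a map $\omega\to\Phi^!\omega(Z)$ which vanishes to order $n_i-1$ along $Z_{i-1}$, followed by the $\cO_X$-linear trace of $\Phi$.

So $T'P$ has a pole of order exactly $n_i\mu_i$ along $Z_{i-1}$. Along $Z_i$, the pole of $T''P$ has order at most
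\[
\lceil(\mu_{i-1}-n_i+1)/n_i\rceil=\lfloor\mu_{i-1}/n_i\rfloor.
\]
Comparing poles along $Z_{i-1}$ in the equation $T'P=chP-T''P$, we find
\[
n_i\mu_i\le\max\bigl(\mu_{i-1}-1,\ \lfloor\mu_{i-2}/n_{i-1}\rfloor\bigr).
\]
If $\mu_i=\mu$, this forces $n_i=n_{i-1}=1$ and $\mu_{i-2}=\mu$. Iterating, every $n_i$ equals $1$, contrary to (G1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{class}: existence for $k=1$]
Let $G$ again be the required Euler product. For $v|l$, adjoin to $A$ universal roots $\alpha_v,\beta_v$ of $X^2-c_vX+\psi(v)$. Take $m$ large and divisible, so that $\epsilon^m=1$ and $l^m=0$ in $A$. The case of weight $1+m$ gives a cusp form of level $\n$ with $q$-expansion $\prod_{v|l}(1-\beta_v[v])\,G$. Taking the coefficient of $1$ in the basis of products of the $\beta_v$ shows that $G\in S_{1+m}(\n;A)$.

Now $G/h_m$ is a section of $\omega$ over the ordinary locus, vanishing at the cusps. Its $q$-expansion shows that it is an eigenvector for each $T_v$ in weight one. By Proposition \ref{poles} it lies in $S_1(\n;A)$.
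\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho'=\rho_g\otimes\epsilon^{k'-1}$, so that $\det\rho'=\epsilon^{k'-1}\psi$. For $v|l\n$ let $c_v$ be the eigenvalue required of a companion. Conditions (a) and (b) of Theorem \ref{class} hold for $\rho_g$ and are preserved by this twist, so they hold for $\rho'$ in weight $k'$.

If $k'\ge2$, condition (c) for $\rho'$ says that $\psi_{v,1}$ is a weak quotient of $\rho'|_{G_v}$. Equivalently, $\epsilon^{k-1}\psi_{v,1}$ is a weak quotient of $\rho_g|_{G_v}$. If $k'=1$, it says that $\rho_g$ is unramified at $v$; the trace is then correct because $\psi_{v,2}$ is a weak quotient. This proves (3).

If $g$ is split at every $v|l$, then (c) holds and $\psi_{v,1}$ is a direct summand of $\rho'|_{G_v}$. This proves (1), including the case $k'=2$.

Finally, if a companion exists, then $\epsilon^{k-1}\psi_{v,1}$ and $\psi_{v,2}$ are both weak quotients of $\rho_g|_{G_v}$. If $g$ is distinguished at $v$ they are genuine quotients. The resulting map to their direct sum is an isomorphism modulo $\m_A$, so it is an isomorphism. This proves (2).
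\end{proof}

\begin{thebibliography}{BLGG}
\bibitem[AM]{AM} R. Adibhatla and J. Manoharmayum, \emph{Higher congruence companion forms}, Acta Arith. 156 (2012).
\bibitem[All1]{All1} P. Allen, \emph{Modularity of nearly ordinary 2-adic residually dihedral Galois representations}, Compos. Math. 150 (2014).
\bibitem[All2]{All2} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[BLGG]{BLGG} T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{Congruences between Hilbert modular forms: constructing ordinary lifts}, Duke Math. J. 161 (2012).
\bibitem[BLR]{BLR} N. Boston, H. Lenstra and K. Ribet, \emph{Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem[BS]{BS} M. Brodmann and R. Sharp, \emph{Local cohomology}, Cambridge University Press, 1998.
\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
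\bibitem[CS]{CS} F. Calegari and J. Specter, \emph{Pseudorepresentations of weight one are unramified}, Algebra Number Theory 13 (2019).
\bibitem[Car1]{Car1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).
\bibitem[Car2]{Car2} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
\bibitem[CHT]{CHT} L. Clozel, M. Harris and R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[CV]{CV} R. Coleman and J. F. Voloch, \emph{Companion forms and Kodaira--Spencer theory}, Invent. Math. 110 (1992).
\bibitem[DDW]{DDW} S. Deo, M. Dimitrov and G. Wiese, \emph{Unramifiedness of weight one Hilbert Hecke algebras}, arXiv:1911.11196.
\bibitem[Dia1]{Dia1} F. Diamond, \emph{Geometric weight-shifting operators on Hilbert modular forms in characteristic $p$}, J. Inst. Math. Jussieu 22 (2023).
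\bibitem[Dia2]{Dia2} F. Diamond, \emph{Kodaira--Spencer isomorphisms and degeneracy maps on Iwahori-level Hilbert modular varieties: the saving trace}, arXiv preprint, 2021.
\bibitem[Dia3]{Dia3} F. Diamond, \emph{Compactifications of Iwahori-level Hilbert modular varieties}, J. Number Theory 263 (2024).
\bibitem[DW]{DW} M. Dimitrov and G. Wiese, \emph{Unramifiedness of Galois representations attached to Hilbert modular forms mod $p$ of weight $1$}, arXiv:1508.07722.
\bibitem[DT]{DT} A. Dotto and J. Thorne, \emph{On the modularity of residually reducible Galois representations of rank 2}, arXiv:2610.41764.
\bibitem[ERX]{ERX} M. Emerton, D. Reduzzi and L. Xiao, \emph{Unramifiedness of Galois representations arising from Hilbert modular surfaces}, Forum Math. Sigma 5 (2017).
\bibitem[Gee]{Gee} T. Gee, \emph{Companion forms over totally real fields, II}, Duke Math. J. 136 (2007).
\bibitem[GK]{GK} T. Gee and P. Kassaei, \emph{Companion forms in parallel weight one}, Compos. Math. 149 (2013).
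\bibitem[GLS]{GLS} T. Gee, T. Liu and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).
\bibitem[Gro]{Gro} B. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. 61 (1990).
\bibitem[Hid1]{Hid1} H. Hida, \emph{On $p$-adic Hecke algebras for $\GL_2$ over totally real fields}, Ann. of Math. 128 (1988).
\bibitem[Hid2]{Hid2} H. Hida, \emph{On nearly ordinary Hecke algebras for $\GL(2)$ over totally real fields}, Adv. Stud. Pure Math. 17 (1989).
\bibitem[HE]{HE} M. Hochster and J. Eagon, \emph{Cohen--Macaulay rings, invariant theory, and the generic perfection of determinantal loci}, Amer. J. Math. 93 (1971).
\bibitem[Jar]{Jar} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. 116 (1999).
\bibitem[Kas]{Kas} P. Kassaei, \emph{Mod $p$ Hilbert modular forms of parallel weight one: the ramified case}, arXiv:1711.01680.
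\bibitem[Kha]{Kha} C. Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, with an appendix by G. B\"ockle, Invent. Math. 154 (2003).
\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).
\bibitem[Kis1]{Kis1} M. Kisin, \emph{Modularity of 2-dimensional Galois representations}, Current Developments in Mathematics 2005.
\bibitem[Kis2]{Kis2} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).
\bibitem[Kis3]{Kis3} M. Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).
\bibitem[NT]{NT} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pan]{Pan} L. Pan, \emph{The Fontaine--Mazur conjecture in the residually reducible case}, J. Amer. Math. Soc. 35 (2022).
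\bibitem[PR]{PR} B. Perrin-Riou, \emph{Repr\'esentations $p$-adiques ordinaires}, Ast\'erisque 223 (1994).
\bibitem[Raj]{Raj} A. Rajaei, \emph{On the levels of mod $l$ Hilbert modular forms}, J. Reine Angew. Math. 537 (2001).
\bibitem[Sho]{Sho} J. Shotton, \emph{The Breuil--M\'ezard conjecture when $l\ne p$}, Duke Math. J. 167 (2018).
\bibitem[Ski]{Ski} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[SW1]{SW1} C. Skinner and A. Wiles, \emph{Base change and a problem of Serre}, Duke Math. J. 107 (2001).
\bibitem[SW2]{SW2} C. Skinner and A. Wiles, \emph{Nearly ordinary deformations of irreducible residual representations}, Ann. Fac. Sci. Toulouse Math. 10 (2001).
\bibitem[Sno]{Sno} A. Snowden, \emph{Singularities of ordinary deformation rings}, Math. Z. 288 (2018).
\bibitem[Tho1]{Tho1} J. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois representations}, J. Amer. Math. Soc. 28 (2015).
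\bibitem[Tho2]{Tho2} J. Thorne, \emph{Automorphy of some residually dihedral Galois representations}, Math. Ann. 364 (2016).
\bibitem[Wie]{Wie} G. Wiese, \emph{On Galois representations of weight one}, Doc. Math. 19 (2014).
\bibitem[Wil]{Wil} A. Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. 94 (1988).
\end{thebibliography}

\end{document}
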